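\documentclass[12pt]{article}
\usepackage{amsmath, amssymb, amsthm, latexsym}
\newcommand{\C}{\mathbb{C}}
\newcommand{\T}{{\cal T}}
\newcommand{\EL}{{\cal EL}}
\newcommand{\G}{{\cal G}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\head}[1]{\par\vspace{4mm}\noindent{\bf #1}\par\nopagebreak\vspace{1mm}}
\newcommand{\stat}[2]{\par\vspace{3mm}\noindent{\bf #1} {\it #2}\par\vspace{1mm}}
\newcommand{\pf}{\par\noindent{\bf Proof}\par\nopagebreak}
\begin{document}

\begin{center}
{\bf Topological rigidity in}\\ {\bf the deformation theory of Kleinian groups}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
Anderson, Canary, Holt, McMullen, Bromberg and others have found points at which deformation spaces of Kleinian groups are not manifolds. We classify the boundary points of the space of Kleinian surface groups by their local topology. For a closed surface of genus at least four, two boundary points have homeomorphic pointed neighbourhoods if and only if their hyperbolic 3-manifolds are isometric. Every self-homeomorphism of the space acts on its boundary as a mapping class, up to complex conjugation. For manifolds with incompressible boundary we show that the local topology at a point with one degenerate end, of genus at least four, and no cusps determines the isometry type of that end.
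\end{abstract}

\head{Introduction}

Let $M$ be a compact, oriented, hyperbolizable 3-manifold whose boundary is non-empty, incompressible and free of tori. The conjugacy classes of discrete, faithful representations of $\pi_1(M)$ in $PSL_2(\C)$, with the algebraic topology, form a space $AH(M)$. Its interior $CC(M)$ in the character variety consists of the convex co-compact representations and is a union of open balls. The Ending Lamination Theorem \cite{BCM} lists the points of the boundary $\partial AH(M)=AH(M)-CC(M)$. The invariants in that list are discontinuous, however, so the list does not say what the space looks like near those points.

Anderson and Canary \cite{AC} discovered that two of the balls can have intersecting closures, and Holt \cite{Ho} showed that in their examples all of the closures meet at a single point. Anderson, Canary and McCullough \cite{ACM} determined which closures intersect. A ball can also bump itself (McMullen \cite{Mc3}, Bromberg and Holt \cite{BH}), and spaces of surface groups are not locally connected (Bromberg \cite{Br}, Magid \cite{Mag}). In the other direction, Brock, Bromberg, Canary and Minsky \cite{BBCM} proved that none of this occurs at a representation without parabolics; see also \cite{BBCLM}. Minsky \cite{Mi1} proved that the closure of a punctured torus Bers slice is a disk, so all of its boundary points look alike.

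These results sort boundary points into a few kinds. We ask exactly when two boundary points look alike. For surface groups of genus at least four the answer is that they do so only when they give the same hyperbolic manifold. Thus the topology of an arbitrarily small neighbourhood records the ending laminations, the cusps and even the moduli of the conformal boundary. This includes the points which \cite{BBCM} shows to be well behaved.

The closest earlier rigidity theorem known to us is Ohshika's \cite{Oh}: self-homeomorphisms of the reduced Bers boundary come from mapping classes. That boundary is a non-Hausdorff quotient in which each quasiconformal deformation space has been collapsed to a point. Like Ohshika, we follow Ivanov's plan of passing to the complex of curves. Here the loci where a curve is parabolic must first be recognized topologically, and the conformal parameters must be recovered afterwards. For the first task we use Bromberg's observation \cite{Br} that a bounded island of discreteness in a family of rank two cusps obstructs local connectivity. For the second we use the geometric limits of Kerckhoff and Thurston \cite{KT}.

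Section I contains the statements. Section II collects the known theorems that we need and proves eight lemmas. The two main theorems are proved in sections III and IV.

\head{I: The spaces}

Throughout, $M$ and $M'$ are as above and are not twisted $I$-bundles. Let $m$ be the complex dimension of $CC(M)$. Fix a component $S$ of $\partial M$. We write $AH(S)$ for $AH(S\times I)$ and $r:AH(M)\to AH(S)$ for restriction. The side of $r(\rho)$ facing out of $M$ is its {\it top}.

The curve graph ${\cal C}(S)$ is hyperbolic \cite{MM}, and its boundary is the space $\EL(S)$ of filling ending laminations \cite{Kl}. Let $x$ lie in the Teichm\"uller space $\T(\partial M-S)$, which is a point if $\partial M=S$. Let $\xi$ be a point of $\T(S)$, a marked Riemann surface with nodes, or a point of $\EL(S)$. We write $Q(x,\xi)$ for the representation uniformizing $M$ with end invariants $x$ and $\xi$, when it exists. Nodes correspond to cusps. The points $Q(x,\lambda)$ with $\lambda\in\EL(S)$ have no cusps and one degenerate end. Primes denote the corresponding objects for $M'$.

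\stat{Theorem A}{Let $S\subset\partial M$ and $S'\subset\partial M'$ have genus at least four. Let $\rho_0=Q(x_0,\lambda_0)$ and $\rho_0'=Q'(x_0',\lambda_0')$, where $\lambda_0\in\EL(S)$ and $\lambda_0'\in\EL(S')$. Suppose that $h$ is a homeomorphism from a neighbourhood of $\rho_0$ in $AH(M)$ to a neighbourhood of $\rho_0'$ in $AH(M')$ with $h(\rho_0)=\rho_0'$. Then there is a homeomorphism $\varphi:S\to S'$ such that $r'(h(\rho))\circ\varphi_*$ is conjugate to $r(\rho)$ for every $\rho\in\partial AH(M)$ near $\rho_0$. The conjugating isometry of $\mathbb{H}^3$ preserves orientation if and only if $\varphi$ does.}

In particular the two degenerate ends are isometric. Each of the books of $I$-bundles studied in \cite{AC} and \cite{Ho} has a boundary component of genus at least four. So in those examples continuum many local homeomorphism types occur on the frontier of every component of the interior.

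For surface groups we can treat every boundary point. Let $\G\cong Mod^{\pm}(S)\times\mathbb{Z}_2$ be the group of homeomorphisms of $AH(S)$ generated by changes of marking and complex conjugation. Two points lie in the same $\G$-orbit exactly when their quotient manifolds are isometric.

\stat{Theorem B}{Let $S$ be a closed surface of genus at least four, and let $h:U\to U'$ be a homeomorphism between open subsets of $AH(S)$. Then $h(\rho)\in\G\rho$ for every $\rho\in U\cap\partial AH(S)$. Hence two points of $\partial AH(S)$ have homeomorphic pointed neighbourhoods in $AH(S)$ if and only if their quotient manifolds are isometric.}

Each local type therefore occurs only countably often on the boundary, and $AH(S)$ is not a manifold with boundary near any boundary point. At the end of the paper we determine the action of the homeomorphism group of $AH(S)$ on the boundary (Corollary C). We also give the corresponding classification for acylindrical manifolds with connected boundary (Corollary D). Our proofs do not cover genus two or three.

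\head{II: Preliminaries}

\head{Definitions}

A {\it curve} is an isotopy class of essential simple closed curves. For a curve $q$ set $t_q(\rho)=\tr^2\rho(q)-4$, and let $P_q\subset AH(M)$ be the closed set where $q$ is parabolic. We fix a metric on $AH(M)$. We shall often use that the $K$-quasiconformal deformations of a representation are close to it when $K$ is close to $1$, uniformly on compact sets.

If $M\neq S\times I$, the curves on $S$ which are homotopic into the characteristic submanifold form a bounded, possibly empty, subset of ${\cal C}(S)$. A curve is {\it remote} if it has distance at least three from this subset. If $M=S\times I$ we call every curve remote. A remote curve is indivisible in $\pi_1(M)$ and is not homotopic in $M$ to a power of another curve on $S$.

For $\gamma$ remote, let $Z_\gamma$ be the set of points $Q(x,Y)$ with $Y\in\T(S-\gamma)$. Let $Z_\gamma(B)$ be the subset where $x\in B$. In $AH(S)$, let $Z_\gamma^+$ and $Z_\gamma^-$ be the sets of geometrically finite representations whose only cusp is $\gamma$, on the top and on the bottom respectively. Then $r(Z_\gamma)\subset Z_\gamma^+$.

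Surfaces with nodes carry the topology of augmented Teichm\"uller space. A sequence of end invariants on $S$ converges to $\lambda\in\EL(S)$ if its parabolic curves, shortest curves or filling laminations, as the case may be, converge to $\lambda$ in ${\cal C}(S)\cup\EL(S)$.

\head{End invariants and traces}

\stat{Theorem 1.}{
\begin{enumerate}
\item $AH(M)$ is the closure of $CC(M)$. Its points are determined by their marked homeomorphism types and end invariants {\rm(\cite{BCM}; see \cite[\S2]{BBCM})}.
\item If $\rho_n\to\rho$ and every parabolic of $\rho$ is parabolic for each $\rho_n$, then the convergence is strong. Rank two cusps are allowed here {\rm\cite{Ev}}.
\item A sequence converges strongly to $\rho$ if and only if it eventually has the marked homeomorphism type of $\rho$ and its end invariants converge to those of $\rho$. All doubly incompressible end invariants occur {\rm\cite{AL}}. In particular $Q(x,\xi)$ exists if the nodes of $\xi$, if any, are remote, and $Q$ is continuous. Every $\rho$ is the endpoint of a path of geometrically finite representations with the same parabolic locus.
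\item $AH(M)$ is locally connected at each point without parabolics {\rm\cite[Theorem 1.1]{BBCM}}.
\item The length $\ell_\sigma(\mu)$ is continuous on $AH(S)\times{\cal ML}(S)$. It vanishes exactly when each component of $\mu$ is a parabolic curve or an ending lamination of $\sigma$ {\rm\cite{Bro}}.
\item Given $\epsilon>0$ there is a $K$ such that a curve $e$ has $\ell_\sigma(e)<\epsilon$ whenever the projections of the two end invariants of $\sigma\in AH(S)$ to the annulus about $e$ are at distance at least $K$ {\rm(\cite{Mi2}; see \cite[\S2.3]{BBCM})}.
\end{enumerate}}

\stat{Theorem 2.}{Let $\Gamma$ be a finitely generated, torsion-free, non-elementary Kleinian group. Near $\Gamma$, the characters for which its rank two subgroups remain parabolic form a manifold. On this manifold the functions $t_q$, one for each rank one cusp, have independent differentials {\rm\cite[Theorem 8.44]{Ka}}. If $\Gamma$ is geometrically finite, the nearby common zeros of the $t_q$ are quasiconformal deformations of small dilatation {\rm\cite{Mar}}. Conversely, an open set of discrete, faithful representations in the zero set of some of the $t_q$ consists of geometrically finite representations with no further cusps {\rm\cite{Su}}.}

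Thus $Z_\gamma$ is open in the smooth hypersurface $t_\gamma=0$.

By Theorem 1, every $\rho$ close enough to $Q(x_0,\lambda_0)$ uniformizes $M$, has conformal boundary $x(\rho)$ close to $x_0$ on $\partial M-S$, and has end invariants on $S$ close to $\lambda_0$. Its parabolic locus is then a collection of disjoint remote curves on $S$. We call such a neighbourhood of $Q(x_0,\lambda_0)$ {\it standard}. On a standard neighbourhood $x(\rho)$ is continuous: it is bounded, and a limit of points in Bers slices with convergent bases lies in the closure of the limiting slice \cite{Be}.

The set $\partial AH(M)$ locally separates the character variety at each of its points, and a complex hypersurface does not. So each $P_q$ is nowhere dense in $\partial AH(M)$, and the points without parabolics are residual there.

\head{Combination and Dehn surgery}

\stat{Theorem 3. (Klein--Maskit combination; \cite[VII]{Mas}, \cite[\S8]{Mo})}{Let $N_1$ and $N_2$ be geometrically finite hyperbolic manifolds. Let $F_i$ be a union of components of the conformal boundary of $N_i$ whose groups are quasifuchsian. Suppose that the groups of $F_1$ and $F_2$ are identified by M\"obius conjugacies in such a way that $F_1$ and $F_2$ use opposite components of each domain of discontinuity. Then the amalgamated representation is discrete, faithful and geometrically finite. Its quotient, with conformal boundary attached, is obtained by gluing along $F_1=F_2$. The remaining boundary components keep their conformal structures.}

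Let $\sigma$ be a representation of $\pi_1(S)$ for which $\sigma(\gamma)$ is close to a parabolic. Write $\sigma(\gamma)=\exp\nu$, where $\nu\in sl_2(\C)$ has small eigenvalues $\pm L/2$. For $w\in\C$, define the {\it twist} $\sigma_\gamma^w$ as follows. If $\gamma$ separates, conjugate one side by $\exp(w\nu)$. Otherwise multiply the stable letter by $\exp(w\nu)$. This is holomorphic in $(\sigma,w)$, and $\sigma_\gamma^n=D^{-n}\sigma$ for $n\in\mathbb{Z}$, where $D$ is a Dehn twist about $\gamma$. When $\sigma(\gamma)$ is $z\mapsto z+1$, the element $\exp(w\nu)$ is $z\mapsto z+w$.

Let $\sigma\in Z_\gamma^+$. The combination theorems over a parabolic subgroup (in the form used in \cite{Ho} and \cite{Kr}) show that $\sigma_\gamma^w\in Z_\gamma^-$ for $\Im w\gg0$ and $\sigma_\gamma^w\in Z_\gamma^+$ for $\Im w\ll0$. This fixes our choice of direction for the twist.

A {\it $\gamma$-pair} is a point $(\rho,w)\in Z_\gamma\times\C$ such that $r(\rho)_\gamma^w$ is discrete, faithful and geometrically finite, its only bottom cusp is $\gamma$, and all nodes of its top boundary $\xi$ cross $\gamma$. We call $(x(\rho),\xi)$ the {\it boundary} of the pair. By Theorem 3, applied along $S-\gamma$, the group
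\[
\Gamma(\rho,w)=\langle\rho(\pi_1(M)),\exp(w\nu)\rangle
\]
is geometrically finite. It uniformizes the manifold $\widehat M$ obtained by removing a pushed-in copy of $\gamma$ from $M$, with conformal boundary $(x(\rho),\xi)$.

Conversely, by hyperbolization and the Ahlfors--Bers parametrization, each $(x,\xi)$ whose nodes cross $\gamma$ is the boundary of a unique $\gamma$-pair. For a fixed set of nodes this correspondence is a homeomorphism. We denote the first member of the pair by $y(x,\xi)$. The coordinates $(\rho,w)$ are local coordinates on the manifold which Theorem 2 associates to $\widehat M$; see \cite[\S3]{Br}.

The slope $\gamma^n\exp(-w\nu)$ has normalized length $|n-w|/\sqrt{|\Im w|}$. The filling theorem \cite[Theorem 2.5]{Br} says that a slope of large normalized length can be filled without changing the conformal boundary. The metric changes, outside any prescribed thin part of the cusp, by a bilipschitz factor which tends uniformly to $1$. See also \cite[Theorem 1.2]{Mag}. In our notation this gives the following.

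\stat{Theorem 4. (Dehn surgery)}{Given a compact set $K\subset AH(M)$ and $\epsilon>0$, there is an $L_0$ with the following property. If $(\rho,w)$ is a $\gamma$-pair with $\rho\in K$ and boundary $(x,\xi)$, and $|n-w|^2\geq L_0|\Im w|$, then $Q(x,D^n\xi)$ exists and is within $\epsilon$ of $\rho$.

Suppose that $(\rho,w_i)$ are $\gamma$-pairs with boundaries $(x,\xi_i)$, that $w_i\to w$ and that $n_i\to\infty$. Then $\rho_i=Q(x,D^{n_i}\xi_i)$ can be normalized so that $\rho_i\to\rho$, so that $\rho_i(\gamma)^{n_i}\to\exp(w\nu)$, and so that the images of the $\rho_i$ have the same geometric limits as the groups $\Gamma(\rho,w_i)$. In particular $D^{-n_i}r(\rho_i)\to r(\rho)_\gamma^w$.}

\noindent{\bf Some Notation:} Let $H_\epsilon=\{4\sinh^2(L/2)\ |\ |L|^2<\epsilon\,\Re L\}$. This set is open and connected. For each $\theta<\pi$ it contains all sufficiently small $t\neq0$ with $|\arg t|\leq\theta$.

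In the first lemma the surface may have punctures, which are kept parabolic.

\stat{Lemma 1}{Let $\sigma$ be a geometrically finite surface group with non-peripheral cusps $q_1,\ldots,q_k$. There is an $\epsilon>0$ such that every $\sigma'$ near $\sigma$ with all $t_{q_j}(\sigma')\in H_\epsilon\cup\{0\}$ is discrete, faithful and geometrically finite. Its non-peripheral cusps are the $q_j$ with $t_{q_j}(\sigma')=0$, on the same sides as for $\sigma$.}

\pf
Suppose that discrete, faithful representations converge to $\sigma$, and that each $q_j$ either stays parabolic or has complex length satisfying $|L|^2/\Re L\to0$. McMullen shows that the convergence is then strong, and that the representations are eventually geometrically finite with convergent truncated convex cores \cite[\S\S4--5]{Mc4}. So, for small $\epsilon$ and a small neighbourhood, the conclusion holds for those $\sigma'$ which are discrete and faithful.

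Take the neighbourhood to be a polydisk in coordinates which include the $t_{q_j}$. Prescribe which $t_{q_j}$ vanish, and require the others to lie in $H_\epsilon$. This defines a connected set $R$. Its discrete, faithful points form a closed subset, which is open by the first paragraph and Theorem 2.

To see that this subset is non-empty, open the appropriate nodes of the conformal boundary to geodesics of length $l\to0$. The resulting groups converge to $\sigma$. They satisfy $|L|^2/\Re L\leq2l$ by the complex form of Bers' inequality \cite[\S6]{Mc1}, so they eventually lie in $R$. $\Box$

\stat{Lemma 2}{If a connected $n$-manifold is covered by countably many closed sets whose pairwise intersections have dimension at most $n-2$, then one of the sets is the whole manifold.}

\pf
It is enough to treat an open ball. The union $E$ of the pairwise intersections has dimension at most $n-2$. By Mazurkiewicz's theorem, any two points outside $E$ lie on a continuum missing $E$. By Sierpi\'nski's theorem this continuum lies in a single one of the closed sets. (See \cite{En} for both.) The complement of $E$ is dense, so the lemma follows. $\Box$

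\stat{Lemma 3}{Fix a non-separating curve $c$. There is a finite set $\Sigma\subset Mod(S)$ with the following property. Given $R>0$ and a neighbourhood ${\cal O}$ of $\lambda\in\EL(S)$, any $g,g'$ with $gc$ and $g'c$ close enough to $\lambda$ are joined by a sequence $g=g_0,\ldots,g_k=g'$ such that $g_i^{-1}g_{i+1}\in\Sigma$ and the $R$-ball about each $g_ic$ lies in ${\cal O}$.}

\pf
Join $gc$ to $g'c$ by a path of non-separating curves within bounded distance of a geodesic. By hyperbolicity its $R$-neighbourhood lies in ${\cal O}$ if its ends are close enough to $\lambda$. There are finitely many orbits of edges, and the stabilizer of $c$ is finitely generated. So a fixed finite set $\Sigma$ suffices to lift every such path to $Mod(S)$. $\Box$

\stat{Lemma 4}{Let $\rho\in Z_\gamma$. For uncountably many $w\in\C$ there are $\gamma$-pairs $(\rho,w_i)$, with boundaries $(x,X_i)$ and $X_i\in\T(S)$, such that $w_i\to w$, the $X_i$ converge to a point of $\EL(S)$, and $\Gamma(\rho,w_i)\to\Gamma(\rho,w)$ strongly.}

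\pf
Put $\sigma=r(\rho)$. The open set $I=\{w\ |\ \sigma_\gamma^w\in Z_\gamma^-\}$ contains one half-plane and misses another, so its frontier is uncountable. Traces in $\Gamma(\rho,w)$ are polynomials in $w$. So at all but countably many points $w$ of the frontier, no new element of $\pi_1(\widehat M)$ becomes parabolic.

Take such a $w$, and $w_i\in I$ tending to it. By Theorem 1, both $\Gamma(\rho,w_i)$ and $\sigma_\gamma^{w_i}$ converge strongly. Since $w\notin I$, the limit $\sigma_\gamma^w$ is not geometrically finite. Its bottom ends are geometrically finite, because the groups of $S-\gamma$ are quasifuchsian. Its top end is therefore degenerate, and the $X_i$ converge to the ending lamination. $\Box$

Let $\sigma$ be a representation of $\pi_1(S)$ for which the curve $a$ is parabolic. We call $\sigma$ {\it $a$-wild} if there is a bounded open set $\Delta\subset\C$ such that
\[
\sigma_a^w\notin AH(S)\ \text{ for all }w\in\partial\Delta,\qquad
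\sigma_a^{w_0}\in Z_a^-\ \text{ for some }w_0\in\Delta .
\]
This is an open condition on the hypersurface $t_a=0$. The next lemma is a form of Bromberg's mechanism.

\stat{Lemma 5}{If $\rho\in Z_a$ and $r(\rho)$ is $a$-wild, then $AH(M)$ is not locally connected at $\rho$.}

\pf
Since $AH(S)$ is closed, $\rho$ has a neighbourhood $U$ in $AH(M)$ such that $r(\rho')_a^w\notin AH(S)$ for all $\rho'\in U$ and $w\in\partial\Delta$. Let
\[
O_n=\{\rho'\in U\ |\ (n-w)L(\rho')\in2\pi i(\mathbb{Z}-\{0\})\text{ for some }w\in\Delta\},
\]
where $\pm L$ is the complex length of $a$. The displayed relation gives $\exp(w\nu)=\exp(n\nu)$, and hence $r(\rho')_a^w=r(\rho')_a^n\in AH(S)$. So the relation never holds with $w\in\partial\Delta$. It follows that $O_n$ is open and closed in $U$. It does not contain $\rho$.

Apply Theorem 4 to the $a$-pair $(\rho,w_0)$. We obtain $\rho_n\to\rho$, with $\rho_n(a)=\exp\nu_n$, such that $\exp(n\nu_n)\to\exp(w_0\nu)$. The logarithm of $\exp(n\nu_n)$ near $w_0\nu$ commutes with $\nu_n$. It therefore equals $w_n\nu_n$, where $w_n\to w_0$. Thus $\exp((n-w_n)\nu_n)=1$, and $\rho_n\in O_n$ for large $n$. So the component of $\rho$ in $U$ is not a neighbourhood of $\rho$. $\Box$

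We now construct a source of wildness which is supported on a small subsurface. Let $W$ be a twice-punctured torus, and let $a$ and $e$ be disjoint non-separating curves cutting it into two pairs of pants. Let $V=W-a$, a four-punctured sphere.

\stat{Lemma 6}{There are a bounded open ball ${\cal Y}\subset\T(V)$ and an $\epsilon_0>0$ with the following property. Let $u$ be a quasifuchsian representation of $\pi_1(V)$ with top boundary in ${\cal Y}$ and $\ell_u(e)<\epsilon_0$. Then $u$ extends to a geometrically finite representation $\eta$ of $\pi_1(W)$ whose only non-peripheral cusp is $a$, on the bottom. Moreover there is a bounded open set $\Delta\ni0$ such that no $\eta_a^w$ with $w\in\partial\Delta$ is discrete and faithful.}

\pf
We first find an example in which $e$ is parabolic, using the matrices of Keen, Parker and Series \cite{KPS}:
\[
A=\begin{pmatrix}1&2\\0&1\end{pmatrix},\qquad
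E=\begin{pmatrix}1&0\\2&1\end{pmatrix},\qquad
T=\begin{pmatrix}1&\tau\\0&1\end{pmatrix}\begin{pmatrix}1&0\\\upsilon&1\end{pmatrix}.
\]
Here $A$ and $E$ represent $a$ and $e$. The two pants groups are $\langle A,E\rangle$ and $\langle A,TET^{-1}\rangle$, and the punctures are $AE^{-1}$ and $ATE^{-1}T^{-1}$. Every discrete, faithful representation with $a$, $e$ and the punctures parabolic is conjugate to one of these. Twisting along $a$ translates $\tau$ by $\pm2w$ and fixes $\upsilon$.

If $\tau$ is real, then $\langle A,E,TET^{-1}\rangle$ is a subgroup of $PSL_2(\mathbb{R})$ containing the lattice $\langle A,E\rangle$. The index would be infinite for a faithful representation. So the representation is not both discrete and faithful. The same holds if $\upsilon$ is real.

The elements $b=A^{-1}T$ and $b'=TE^{-1}$ represent another pants decomposition of $W$. Its pants groups are $\langle b,b'\rangle$ and $\langle AbA^{-1},b'\rangle$. We have
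\[
\tr b=2+(\tau-2)\upsilon,\qquad \tr b'=2+\tau(\upsilon-2).
\]
By hyperbolization there is a geometrically finite group with cusps $a,e$ on one side and $b,b'$ on the other. Its parameters are not real, so $(\tau-2)\upsilon=\tau(\upsilon-2)=-4$. Up to complex conjugation it is therefore the group with $\tau=\upsilon=1+i\sqrt3$.

For small $s>0$ let $\eta_0$ have parameters
\[
\tau_0=1+i(\sqrt3-2s),\qquad \upsilon_0=1+i(\sqrt3-s).
\]
Then $t_b=-4(3\sqrt3-i)s+O(s^2)$, and $t_{b'}$ is its complex conjugate. By Lemma 1, $\eta_0$ is geometrically finite, and its non-peripheral cusps are $a$ and $e$, on the same side.

Keep $\upsilon=\upsilon_0$ and consider the triangle in the $\tau$-plane with vertices $0$, $2$ and $\upsilon_0$. It contains $\tau_0$ in its interior, and its base is real. On the other two sides $\tau=\theta\upsilon_0$ or $\tau=2+\theta(\upsilon_0-2)$, with $0<\theta\leq1$. There one of $b',b$ has trace $2-\theta|\upsilon_0|^2\in(-2,2)$ and is elliptic. So no point of the boundary of the triangle is discrete and faithful. This gives a set $\Delta$ for $\eta_0$, and the same $\Delta$ serves for all representations near $\eta_0$.

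After complex conjugation if necessary, $a$ and $e$ are on the bottom of $\eta_0$. For $X\in\T(W)$, let $\eta(X)$ be the group with these bottom cusps and top boundary $X$. Let $k(X)\in\T(V)$ be the top boundary of its restriction to $V$. Write $\eta_0=\eta(X_0)$ and $Y_0=k(X_0)$. The holomorphic map $k$ is not constant, since $k(X)$ determines the restriction to $V$, and this restriction varies with $\upsilon$.

It suffices to prove the following claim. If $u_i$ is quasifuchsian, with top boundary $Y_i\to Y_0$ and $\ell_{u_i}(e)\to0$, then for large $i$ it has an extension with the required cusp, and these extensions converge to $\eta_0$.

Let $\eta_i(X)$ be the group of $W$ with top boundary $X$, a bottom cusp at $a$, and the same bottom boundary as $u_i$. Let $k_i(X)$ be the top boundary of its restriction to $V$. By the Schwarz lemma no curve is longer on $k_i(X)$ than on $X$. So the sequence $k_i(X)$ is bounded, and the restriction is a uniformly quasiconformal deformation of $u_i$.

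By compactness of closures of Bers slices, the $u_i$ and the $\eta_i(X)$ have convergent subsequences. The curve $e$ is parabolic in every limit of the former, and hence in every limit of the latter. A group with top boundary $X$ in which $a$ and $e$ are parabolic must be $\eta(X)$. Thus $\eta_i(X)\to\eta(X)$ and $k_i(X)\to k(X)$.

The $k_i$ are holomorphic, hence $1$-Lipschitz, so they converge locally uniformly. Since $\T(V)$ is one-dimensional, Hurwitz's theorem gives $X_i\to X_0$ with $k_i(X_i)=Y_i$. Then $\eta_i(X_i)$ extends $u_i$ and converges to $\eta_0$. $\Box$

The last two lemmas will recover the conformal parameters.

\stat{Lemma 7}{Let $\rho\in Z_\gamma$, and take a small closed polydisk about $\rho$ with coordinates $(v,t)$, where $t=t_\gamma$ and $|t|\leq R<4$. Let $u\leq1$ be plurisubharmonic on the part of the polydisk in $CC(M)$. Suppose that $\limsup u\leq0$ at each point of $\partial AH(M)$ in the polydisk which has no parabolics. Then $u\leq\sqrt2\,|t/R|^{1/4}$.}

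\pf
Fix a value of $v$ for which the disk $\{v\}\times\{|t|<R\}$ meets $CC(M)$, in a set $G$ say. No element is parabolic on the whole disk, so only countably many points of the closed disk have parabolics. On $G$ the function $t$ omits $[-R,0]$. So the principal branch of $\sqrt2\,\Re(t/R)^{1/4}$ is positive and harmonic on $G$, and it is at least $1$ where $|t|=R$. It majorizes $u$ at all but countably many points of $\partial G$. The extended maximum principle finishes the proof. $\Box$

Let $\gamma$ be non-separating, and let $Y\in\T(S-\gamma)$ have punctures $p_1,p_2$. Let $QD(Y)$ be the space of holomorphic quadratic differentials with at most simple poles at the punctures. Call $Y$ {\it general} if the non-zero elements of $QD(Y)$ have the same set of orders at $p_1$ as at $p_2$. Each of these two sets is constant off a proper analytic subset of $\T(S-\gamma)$, and a mapping class interchanges the punctures. So general points are dense.

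\stat{Lemma 8}{Let $\gamma$ be non-separating, let $\sigma,\sigma'\in Z_\gamma^+$, and suppose that the top boundary $Y$ of $\sigma$ is general. Suppose that $\sigma_\gamma^{w_n}$ and $(\sigma')_\gamma^{w_n'}$ have the same top boundary in $\T(S)$, where $\Im w_n$ and $\Im w_n'$ tend to $+\infty$. Then the restrictions of $\sigma$ and $\sigma'$ to $S-\gamma$ are conjugate.}

\pf
The group $\sigma$ gives $Y$ a projective structure. At $p_j$ choose a projective coordinate $\zeta_j$ in which the cusp is an upper half-plane modulo $\zeta_j\mapsto\zeta_j+1$, and put $z_j=e^{2\pi i\zeta_j}$. By the combination theorem, the top boundary of $\sigma_\gamma^w$ for $\Im w\gg0$ is obtained from $Y$ by the plumbing $z_1z_2=t$, where $t$ is a constant multiple of $e^{2\pi iw}$ (compare \cite{Kr}). The same applies to $\sigma'$. Letting $n\to\infty$ shows that $\sigma'$ also has top boundary $Y$. Let $z_j'$ be its coordinates.

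The two projective structures differ by a quadratic differential $q$. It suffices to show that $q=0$, so suppose that $q\neq0$. After rescaling the $z_j'$ there is a $k\geq1$ with
\[
z_j'=z_j\bigl(1+a_jz_j^k+O(z_j^{k+1})\bigr),\qquad (a_1,a_2)\neq(0,0).
\]
Taking the Schwarzian derivative of $\log z_j'$ with respect to $\log z_j$ gives
\[
q=\bigl(k^3a_jz_j^k+O(z_j^{k+1})\bigr)(dz_j/z_j)^2 .
\]
In particular $q\in QD(Y)$.

For $\psi\in QD(Y)$ let $c_j(\psi)$ be the coefficient of $z_j^k(dz_j/z_j)^2$ at $p_j$, and set
\[
\Phi=a_1c_2+a_2c_1 .
\]
This functional is not zero. If $a_1a_2\neq0$, then $\Phi(q)=2k^3a_1a_2$. If $a_2=0$, then $q$ has order $k-2$ at $p_1$. As $Y$ is general, some $\psi$ has that order at $p_2$, and $\Phi(\psi)\neq0$. The case $a_1=0$ is symmetric.

Interpolate by $z_j^s=z_j+s(z_j'-z_j)$ for $0\leq s\leq1$. The plumbings $z_1^sz_2^s=t$ define a map $F(s,t)$ into the local deformation space of the nodal curve $Y$. The curve $F(0,\cdot)$ is smooth and transverse to the nodal locus. Choose functions $\chi_1,\chi_2,\ldots$ which vanish on this curve and restrict to coordinates on the nodal locus.

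Each $d\chi_l$ is represented by a holomorphic family of quadratic differentials on the fibres. Near the node this family has the form $f(z_1^s,z_2^s,s)(dz_1^s/z_1^s)^2$ with $f$ holomorphic. On the nodal fibre these differentials form a basis $\psi_l$ of $QD(Y)$; see \cite{Wo}.

Changing $s$ changes the gluing by the vector field $\pm(\alpha_1+\alpha_2)z_1^s\,\partial/\partial z_1^s$, where
\[
\alpha_j=\partial_s\log z_j^s=a_j(z_j^s)^k+O\bigl((z_j^s)^{k+1}\bigr).
\]
Up to a universal non-zero factor $\kappa$, the derivative $\partial_s\chi_l(F(s,t))$ is therefore the constant Laurent coefficient of $f\cdot(\alpha_1+\alpha_2)$ on the annulus $z_1^sz_2^s=t$. Let $f_{i,j}$ denote the Taylor coefficients of $f$. Then
\[
\partial_s\chi_l(F(s,t))=\kappa\,t^k(a_1f_{0,k}+a_2f_{k,0})+O(t^{k+1}).
\]
Since $f_{0,0}=0$ and $z_j^s=z_j(1+O(z_j^k))$, we have $f_{k,0}=c_1(\psi_l)$ and $f_{0,k}=c_2(\psi_l)$ for all $s$. Integrating in $s$ gives
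\[
\chi_l(F(1,t))=\kappa\,\Phi(\psi_l)\,t^k+O(t^{k+1}).
\]
For some $l$ this is non-zero for all small $t\neq0$. So near $Y$ the two plumbing curves meet only at $Y$, contrary to hypothesis. $\Box$

\head{III: The Proof of Theorem A}

We first show that $h$ carries each $Z_\gamma$ near $\rho_0$ into a single set $P_\delta$. Failure of local connectivity gives this for small pieces of $Z_\gamma$, and we join the pieces into a connected, dense family. The resulting map on curves comes from a homeomorphism of surfaces. Lemmas 7 and 8 then identify the representations.

We may assume that $h:U\to U'$ is a homeomorphism of standard open neighbourhoods. By invariance of domain, $CC(M')$ also has dimension $m$, and $h$ respects interior and boundary points. Choose a small open ball $B$ about $x_0$. If $\gamma$ is close enough to $\lambda_0$, then $Z_\gamma(B)$ has compact closure in $U$, by Theorem 1. We fix such a $\gamma$ for Steps 1--3.

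\stat{Step 1:}{Small pieces of $Z_\gamma$}

Let $a$ be a curve crossing $\gamma$. Let ${\cal W}_a$ be the set of $\gamma$-pairs $(\rho,w)$ with $\rho\in Z_\gamma(B)$ such that $r(\rho)_\gamma^w$ is $a$-wild and has $a$ as its only top cusp. This is an open subset of the hypersurface $t_a=0$ in $Z_\gamma\times\C$, where traces are evaluated on $r(\rho)_\gamma^w$.

For fixed $\rho$ the polynomial $t_a$ does not vanish when $\Im w\gg0$. So the projection $\pi(\rho,w)=\rho$ has finite fibres on this hypersurface, and is an open map from it to $Z_\gamma$. We claim:
\begin{equation}
\text{for each connected open }R\subset{\cal W}_a\text{ there is a unique }\delta\text{ with }h(\pi(R))\subset P_\delta .
\end{equation}
Here $R$ is non-empty and $\delta$ is a curve on $S'$.

By Theorem 2 the sets $P_\delta\cap P_{\delta'}\cap U'$ have real dimension at most $2m-4$, whereas $\pi(R)$ has dimension $2m-2$. This proves uniqueness, and so it suffices to prove existence locally.

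Let a point of ${\cal W}_a$ have boundary $c_0$, and let $C$ be a small open ball about $c_0$ in $B\times\T(S-a)$. For $c=(x,Y)\in C$ put $\rho_n(c)=Q(x,D^nY)$. By Theorem 4, $\rho_n(c)\to y(c)$, and $D^{-n}r(\rho_n(c_0))$ converges to an $a$-wild representation.

Now $\rho_n(c)$ is a quasiconformal deformation of $\rho_n(c_0)$ whose dilatation is controlled by the radius of $C$. So if $C$ is small and $n$ is large, every $\rho_n(c)$ lies in $U$ and $r(\rho_n(c))$ is $D^na$-wild. By Lemma 5, $AH(M')$ is not locally connected at any point of $h(\rho_n(C))$. By Theorem 1(4) each of these points has a parabolic. Since $C$ has dimension $2m-2$, Lemma 2 gives a curve $\delta_n$ with $h(\rho_n(C))\subset P_{\delta_n}$.

Pass to a subsequence so that $\delta_n$ converges projectively to $\mu$. If the support of $\mu$ were some $\lambda\in\EL(S')$, then Theorem 1 would put $h(y(C))$ in the set of points $Q'(x',\lambda)$. That set has dimension $2m-\dim_{\mathbb{R}}\T(S')<2m-2$, which is impossible.

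So $\mu$ has a closed leaf $\delta$, or a component filling a proper subsurface with a boundary curve $\delta$. By Theorem 1(5), $\mu$ has length zero throughout $h(y(C))$. Hence $\delta$ is parabolic there. This proves (1).

\stat{Step 2:}{Joining the pieces}

Let $c_0,\ldots,c_{2g}$ be the Humphries curves on $S$, where $g$ is the genus. Thus $c_1,\ldots,c_{2g}$ is a chain and $c_0$ meets only $c_4$. Identify the surface $W$ of Lemma 6 with a regular neighbourhood of $c_1\cup c_2\cup c_3$. A {\it site} is an image of $(W,a,e,{\cal Y})$ under an element of $Mod(S)$. Two sites are {\it adjacent} if their subsurfaces are disjoint.

The graph of sites is connected. Following Putman \cite{Pu}, it is enough to join the standard site to its images under the Humphries twists. Each of these twists keeps $W$ inside a regular neighbourhood of $c_1\cup\cdots\cup c_4$. So the standard site and all these images are adjacent to a site on a neighbourhood of $c_6\cup c_7\cup c_8$. This uses $g\geq4$.

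Call a site {\it far} if its curve $a$ has distance at least three from $\gamma$. By Lemma 3, for each $\lambda\in\EL(S)$ all sites close enough to $\lambda$ lie in one component of the graph of far sites. This component is a locally constant function of $\lambda$, and $\EL(S)$ is connected \cite{Ga}. So it is the same component ${\cal K}$ for every $\lambda$.

Fix a far site $s$, and write it as $(W,a,e,{\cal Y})$. The curves $a$, $e$ and $\partial W$ all cross $\gamma$. By Theorem 1(6) there is a power $D_e^k$ of the twist about $e$ with the following property. If a $\gamma$-pair $z=(\rho,w)$ has top boundary containing $V=W-a$ as a component, with structure in $D_e^k{\cal Y}$, then $\sigma=r(\rho)_\gamma^w$ satisfies $\ell_\sigma(e)<\epsilon_0$. We say that such a pair is {\it $s$-prepared}. Its other nodes and components are arbitrary.

Let $z$ be $s$-prepared, with set of nodes ${\cal N}$. The restriction of $\sigma$ to $V$ is quasifuchsian. After a change of marking by $D_e^k$, Lemma 6 extends it to a representation $\eta$ of $W$. Glue the manifold of $\eta$ to that of $\sigma$ along $V$, using Theorem 3.

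The top surface group of the result agrees with $\sigma$ on $S-a$, so it is $\sigma_a^{w_0}$ for some $w_0$. It is geometrically finite, with bottom cusp $a$ and top cusps ${\cal N}-\{a\}$. (It has no cusp at $\gamma$, because $\gamma$ crosses $a$.) For $w'\in\partial\Delta$ the representation $\sigma_a^{w_0+w'}$ restricts to $\eta_a^{w'}$, and so lies outside $AH(S)$.

By Theorem 2 for $\widehat M$, the $t_q$ with $q\in{\cal N}$ are part of a coordinate system on $Z_\gamma\times\C$ at $z$. In a small polydisk about $z$, and for small $\epsilon$, set
\[
R_s(z)=\{t_a=0,\ \ t_q\in H_\epsilon\text{ for all }q\in{\cal N}-\{a\}\}.
\]
Lemma 1 at $\sigma$ shows that these points are $\gamma$-pairs whose only top cusp is $a$. Lemma 1 at $\sigma_a^{w_0}$ shows that their top groups are $a$-wild; note that twisting along $a$ does not change the $t_q$. So $R_s(z)$ is a connected open subset of ${\cal W}_a$ with $z$ in its closure. By (1) it determines a curve $\delta(s,z)$, independent of the polydisk and of $\epsilon$, and
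\begin{equation}
h(\pi(z))\in P_{\delta(s,z)} .
\end{equation}

We show next that $\delta(s,z)$ does not depend on $z$. The $s$-prepared pairs whose nodes are exactly $a$ and $\partial W$ form a connected set $F_s\cong B\times{\cal Y}\times\T(S-W)$. If $z,z'\in F_s$ and $z'$ is near $z$, we can arrange that $R_s(z')\subset R_s(z)$. So $\delta(s,\cdot)$ is constant on $F_s$. If $z$ has additional nodes, open them slightly using Lemma 1. The structure on $V$ changes only slightly, so we obtain $z'\in F_s$ with $R_s(z')\subset R_s(z)$. We may therefore write $\delta(s)$.

Finally, let $s$ and $s'$ be adjacent far sites, with curves $a$ and $a'$. Their subsurfaces are disjoint, so some pair $z$ is prepared for both. We claim that $\pi(R_s(z))$ meets $\pi(R_{s'}(z))$.

The germs at $z$ of $\{t_a=t_q=0\}$ for $q\neq a$, and of $\{t_{a'}=t_q=0\}$ for $q\neq a'$, project to proper analytic germs in $Z_\gamma$. Choose a holomorphic disk through $\pi(z)$ which is contained in none of them. After a ramified change of its parameter $\zeta$, the disk lifts through $z$ to each of the hypersurfaces $t_a=0$ and $t_{a'}=0$.

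Along either lift, each of the other $t_q$ is asymptotic to a non-zero multiple of a positive power of $\zeta$. Choose a ray in the $\zeta$-plane on which none of these finitely many leading terms is a negative real number. For small $\zeta$ on this ray, the lifts lie in $R_s(z)$ and $R_{s'}(z)$ respectively. This proves the claim.

The two projections are open, so the dimension count of Step 1 gives $\delta(s)=\delta(s')$. Thus $\delta(s)$ is constant on ${\cal K}$. Call its value $f(\gamma)$.

\stat{Step 3:}{The pieces are dense}

We show that
\begin{equation}
h(Z_\gamma(B))\subset P_{f(\gamma)} .
\end{equation}
Let $\rho\in Z_\gamma(B)$ and $\epsilon>0$. Take $w_i\to w$ and $X_i\to\lambda$ from Lemma 4. Choose sites $s_i\in{\cal K}$ tending to $\lambda$, and $s_i$-prepared pairs $(\rho_i,w_i')$ with boundaries $(x,\xi_i)$, where $x=x(\rho)$. Then $\xi_i\to\lambda$, and $h(\rho_i)\in P_{f(\gamma)}$ by (2).

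Let $L_0$ be the constant of Theorem 4 for $\epsilon$ and the closure of $Z_\gamma(B)$. The $w_i$ are bounded. So for all large $n$ and all $i$, the point $Q(x,D^nX_i)$ is within $\epsilon$ of $\rho$. Its limit $Q(x,D^n\lambda)$ is then within $\epsilon$ of $\rho$ too.

Choose two such values of $n$ which differ by at least $L_0$. One of them satisfies $|n-\Re w_i'|\geq L_0/2$ for infinitely many $i$, and hence $|n-w_i'|^2\geq L_0|\Im w_i'|$. For these $i$ the point $\rho_i$ is within $\epsilon$ of $Q(x,D^n\xi_i)$, which converges to $Q(x,D^n\lambda)$. So some $\rho_i$ is within $3\epsilon$ of $\rho$. Since $P_{f(\gamma)}$ is closed, (3) follows.

\stat{Step 4:}{The homeomorphism $\varphi$}

We now have a map $f$ on the curves near $\lambda_0$. The same argument for $h^{-1}$ gives a ball $B'$ and a map $f'$ on the curves near $\lambda_0'$.

Let $B_1\subset B$ be a much smaller ball about $x_0$, and let $\gamma$ be close to $\lambda_0$. By invariance of domain, $h(Z_\gamma(B_1))$ is open in the hypersurface $t_{f(\gamma)}=0$. By Theorem 2 it lies in $Z_{f(\gamma)}(B')$. Applying (3) to $h^{-1}$ gives $f'(f(\gamma))=\gamma$. So $f$ is injective near $\lambda_0$.

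If $\gamma_1$ and $\gamma_2$ are disjoint, the closures of $Z_{\gamma_1}(B)$ and $Z_{\gamma_2}(B)$ meet. So $f(\gamma_1)$ and $f(\gamma_2)$ are both parabolic at some point of $U'$, and are disjoint. Applying $f$ and $f'$ to pants decompositions shows that $S$ and $S'$ have the same genus.

Aramayona and Leininger \cite{ArL} prove that the complex of curves is an increasing union of finite subcomplexes on each of which every injective simplicial map into the complex is the restriction of a unique extended mapping class. Choose one of these, ${\cal X}_1$. Choose a second, ${\cal X}_2$, which contains ${\cal X}_1$, its translates by the set $\Sigma$ of Lemma 3, and a curve of every topological type.

Whenever $g\in Mod(S)$ moves ${\cal X}_2$ close to $\lambda_0$, the map $f$ agrees on $g{\cal X}_2$ with a homeomorphism $\varphi_g:S\to S'$. If $g^{-1}g'\in\Sigma$, then $\varphi_g$ and $\varphi_{g'}$ agree on $g'{\cal X}_1$, so they are isotopic. By Lemma 3, a single $\varphi$ agrees with $f$ on all curves near $\lambda_0$.

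If $\varphi$ reverses orientation, replace $M'$ by its mirror image and compose $h$ with complex conjugation. We then identify $S'$ with $S$ by $\varphi$. Approximating laminations by curves, and using (3) and Theorem 1, we find that for $(x,\lambda)$ near $(x_0,\lambda_0)$,
\begin{equation}
h(Q(x,\lambda))=Q'(x',\lambda)\quad\text{for some }x' .
\end{equation}

\stat{Step 5:}{The representations}

Shrink $B$, let $\gamma$ be a non-separating curve close to $\lambda_0$, and let $\rho=Q(x,Y)\in Z_\gamma(B)$. Let $x'$ be the conformal boundary of $h(\rho)$ on $\partial M'-S$. Define a holomorphic map on the interior points near $\rho$ by
\[
J(Q(x_1,X))=Q'(x',X).
\]
By Theorem 1 its values lie in a bounded coordinate neighbourhood of $\rho_0'$. We claim that
\begin{equation}
J(\rho_1)\to h(\rho)\quad\text{as }\rho_1\to\rho\text{ in }CC(M).
\end{equation}

At a boundary point $Q(x_1,\lambda)$ near $\rho$, the map $J$ has the limit $Q'(x',\lambda)$. By (4), $h$ takes the value $Q'(x_1',\lambda)$ there, and $x_1'\to x'$ as the boundary point tends to $\rho$. So the two values differ by a quasiconformal deformation whose dilatation tends to $1$.

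Given $\epsilon>0$, there is therefore a polydisk about $\rho$ in which $\limsup\|J-h(\rho)\|\leq\epsilon$ at every boundary point without parabolics. Apply Lemma 7 to a multiple of $\|J-h(\rho)\|-\epsilon$. It gives the same bound at $\rho$, which proves (5).

Now suppose that $Y$ is general. For $\Im w\gg0$ let $X(w)$ be the top boundary of $r(\rho)_\gamma^w$. By Theorem 4,
\[
Q(x,D^nX(w))\to\rho\qquad\text{and}\qquad Q'(x',D^nX(w))\to y'(x',X(w)).
\]
By (5), $y'(x',X(w))=h(\rho)$. In other words, $(x',X(w))$ is the boundary of a $\gamma$-pair $(h(\rho),w')$.

As $\Im w\to+\infty$, the surface $X(w)$ contains annuli about $\gamma$ whose moduli tend to infinity. Such an annulus lifts to a strip which is precisely invariant under $\langle\gamma\rangle$ in $\Gamma(h(\rho),w')$. So the annulus embeds in the torus $\C/\langle1,w'\rangle$, and $|\Im w'|\to\infty$. The sign of $\Im w'$ is positive, because $\gamma$ is a bottom cusp of $r'(h(\rho))_\gamma^{w'}$.

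By Lemma 8, $r(\rho)$ and $r'(h(\rho))$ are conjugate on $S-\gamma$. By continuity this holds for every $\rho$ in the closure of $Z_\gamma(B)$.

Let $\rho=Q(x,\xi)$, where $x\in B$ and $\xi$ has two nodes $\gamma_1,\gamma_2$ near $\lambda_0$ with connected complement. Then $r(\rho)$ and $r'(h(\rho))$ are conjugate on $S-\gamma_1$ and also on $S-\gamma_2$. The two conjugacies agree on the non-elementary group of $S-\gamma_1-\gamma_2$, so they are equal. The groups of $S-\gamma_1$ and $S-\gamma_2$ generate $\pi_1(S)$, so $r'(h(\rho))=r(\rho)$.

Such points $\rho$ accumulate at every $Q(x,\lambda)$ near $\rho_0$. They are therefore dense in the boundary near $\rho_0$, and the theorem follows. $\Box$

\head{IV: The Proof of Theorem B}

Now $M=S\times I$, $r$ is the identity, and $x$ is the bottom conformal boundary. Let ${\cal S}^+$ be the set of points $Q(x,\lambda)$ with $\lambda\in\EL(S)$. Let ${\cal S}^-$ be its complex conjugate, and put ${\cal S}={\cal S}^+\cup{\cal S}^-$. By Theorem 1, ${\cal S}^\pm\cong\T(S)\times\EL(S)$. By Gabai's theorem \cite{Ga} this space is connected and locally connected.

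The other boundary points without parabolics are doubly degenerate, and by Theorem 1(3) each is the endpoint of a path in ${\cal S}$. So ${\cal S}$ is open and dense among the boundary points without parabolics, and is residual in $\partial AH(S)$.

The elements of $\G$ which do not interchange top and bottom act on end invariants as $Mod^\pm(S)$. The fixed set in $\T(S)$ of a non-trivial one has real codimension at least two. In particular, two elements of $\G$ which agree on a non-empty open subset of ${\cal S}$ are equal.

\stat{Step 1:}{Points without parabolics}

We show that on each connected open subset $C$ of ${\cal S}\cap U$, the map $h$ agrees with one element of $\G$.

Suppose that $\rho$ and $h(\rho)$ both lie in ${\cal S}$. By Theorem A, $h$ agrees with an element of $\G$ on the boundary near $\rho$. Such points are dense, by Baire's theorem. So for some $g\in\G$ the set $\{h=g\}$ has non-empty interior $C_g$ in $C$.

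If $\rho\in C$ is a limit of points of $C_g$, then $h(\rho)=g\rho\in{\cal S}$. So $h$ agrees near $\rho$ with an element of $\G$, which must be $g$. Thus $C_g$ is closed, and $C_g=C$.

Passing to the endpoint of a path in ${\cal S}$, we also obtain $h(\rho)\in\G\rho$ for doubly degenerate $\rho$ without parabolics.

\stat{Step 2:}{Geometrically finite points with one cusp}

By symmetry let $\rho\in Z_\gamma^+\cap U$, with bottom boundary $x$. Take $w$ and $X_i\to\lambda$ as in Lemma 4, and put $\rho_n=Q(x,D^n\lambda)$. This is the strong limit of $Q(x,D^nX_i)$ as $i\to\infty$. Apply Theorem 4 to a diagonal sequence. It shows that $\rho_n\to\rho$, with geometric limit $\Gamma(\rho,w)$.

If $B$ is a small ball about $x$, then for large $n$ the connected set $\{Q(x_1,D^n\lambda)\ |\ x_1\in B\}$ lies in a fixed compact subset of $U$. By Step 1, $h$ agrees on it with some $g_n\in\G$. Fix $x_1\in B-\{x\}$, and pass to a subsequence so that $\tilde\rho_n=Q(x_1,D^n\lambda)$ converges to some $\tilde\rho$. Then $\tilde\rho\neq\rho$, since their bottom boundaries differ. We have
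\[
g_n\rho_n\to h(\rho),\qquad g_n\tilde\rho_n\to h(\tilde\rho)\neq h(\rho).
\]

Convergent representatives of the $g_n\rho_n$ determine base points $p_n$ in the quotient manifolds $N_n$ of the $\rho_n$. These points lie within bounded distance of the convex cores. We claim that they lie within bounded distance of the boundaries of the convex cores.

Suppose not. The injectivity radius in the convex core of a Kleinian surface group is bounded above in terms of $S$ \cite{Ca}. So some geometric limit of $(N_n,p_n)$ has injectivity radius bounded above everywhere. Such a manifold has no non-trivial quasiconformal deformation \cite[Theorem 2.9]{Mc2}. The normalized, uniformly quasiconformal conjugacies from $g_n\rho_n$ to $g_n\tilde\rho_n$ then subconverge to a M\"obius transformation. This gives $h(\tilde\rho)=h(\rho)$, a contradiction.

The boundary of the convex core of $N_n$ faces the fixed surface $x$. It therefore has bounded diameter and carries the marking $\rho_n$ with bounded lengths. So $p_n$ stays within bounded distance of the base points for which the geometric limit is $\Gamma(\rho,w)$. It follows that the image of $h(\rho)$, or of its complex conjugate, is conjugate to a subgroup of $\Gamma(\rho,w)$.

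Let $\hat\rho_w$ denote the representation of $\pi_1(\widehat M)$ onto $\Gamma(\rho,w)$. We have shown that, for uncountably many $w$, either $h(\rho)$ or its complex conjugate has the form $\hat\rho_w\circ\psi$ for a homomorphism $\psi:\pi_1(S)\to\pi_1(\widehat M)$. There are only countably many homomorphisms. So the same $\psi$ and the same alternative occur for infinitely many $w$.

The squared traces of $\hat\rho_w\circ\psi$ are polynomials in $w$, so they are constant. At $w=0$ the additional generator is trivial, and $\hat\rho_0\circ\psi=\rho\circ\psi_0$ for an endomorphism $\psi_0$ of $\pi_1(S)$. Irreducible representations are determined by their characters. So $\rho\circ\psi_0$ is $h(\rho)$ or its complex conjugate. Then $\psi_0$ is injective, and an injective endomorphism of a closed hyperbolic surface group is an automorphism. Hence $h(\rho)\in\G\rho$.

The closed sets $\{h=g\}$, for $g\in\G$, thus cover $Z_\gamma^\pm\cap U$. Their pairwise intersections have codimension at least two. By Lemma 2, $h$ agrees with one element of $\G$ on each component of $Z_\gamma^\pm\cap U$.

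\stat{Step 3:}{All points with parabolics}

Let $\rho\in U$ be geometrically finite, with a cusp $\gamma$. Opening its other cusps by Lemma 1 gives a connected subset of $Z_\gamma^\pm\cap U$. The closure of this subset contains a neighbourhood of $\rho$ in its quasiconformal deformation space. By Step 2, $h$ agrees with one element of $\G$ on that neighbourhood.

Now let $\rho\in U$ be any point with a parabolic. By Theorem 1(3) it is the endpoint of a path in $U$ which lies in one such deformation space. Two elements of $\G$ which agree on an open subset of that space agree on all of it, by analyticity. So $h$ agrees with one element of $\G$ along the path, and hence at $\rho$.

This proves the first assertion of the theorem. The second follows, since $\G$ acts by homeomorphisms. $\Box$

\stat{Corollary C}{{\rm(The symmetries of the boundary)} If $S$ has genus at least four, then every self-homeomorphism of $AH(S)$ agrees on $\partial AH(S)$ with a unique element of $\G\cong Mod^\pm(S)\times\mathbb{Z}_2$.}

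\pf
By Step 1 the homeomorphism agrees with elements $g_\pm$ on the closures of ${\cal S}^\pm$. These closures cover the boundary. Both contain the doubly degenerate group associated to each ordered pair of distinct points of $\EL(S)$. So $g_+^{-1}g_-$ fixes all of these groups, and is trivial. $\Box$

Finally let $M$ be acylindrical with connected boundary $S$. Then $AH(M)$ is compact and has two components, which are complex conjugate. Let $AH_0(M)$ be the one containing the points $Q(X)$. The {\it skinning map} sends $X\in\T(S)$ to the bottom boundary of $r(Q(X))$. By Thurston's theorem its image is bounded (see \cite[\S2.2]{BBCM} for these facts).

Call a homeomorphism $S\to S'$ an {\it equivalence} if it conjugates the skinning map of $M$ to that of $M'$. Since the images are bounded and mapping class groups act properly, there are only finitely many equivalences up to isotopy. By Theorem 1(1), $r$ embeds $AH_0(M)$ in $AH(S)$, and the image is the closure of the graph of the skinning map. So an equivalence induces a homeomorphism $AH_0(M)\to AH_0(M')$.

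\stat{Corollary D}{{\rm(Acylindrical manifolds)} Let $M$ and $M'$ be acylindrical, with connected boundaries of genus at least four. Boundary points $\rho\in AH_0(M)$ and $\rho'\in AH_0(M')$ have homeomorphic pointed neighbourhoods if and only if some equivalence takes $\rho$ to $\rho'$. In particular $AH(M)$ and $AH(M')$ are homeomorphic if and only if the skinning maps are conjugate by a homeomorphism of the boundaries.}

\pf
Let $h$ be a homeomorphism of neighbourhoods taking $\rho$ to $\rho'$. By Baire's theorem, Theorem A applies at a dense set of boundary points. Fix one of them, and identify $S$ with $S'$ by the resulting $\varphi$, as in section III. Take $\gamma$ and $J$ as in Step 5 of that section.

In local coordinates, $F=r'\circ J-r$ is a bounded holomorphic map on the interior near a point of $Z_\gamma$. By (4) and Theorem A, it tends to zero at every nearby boundary point without parabolics. Scale so that $\|F\|\leq1$, and apply Lemma 7 to $1+n^{-1}\log\|F\|$. Letting $n\to\infty$ shows that $F=0$ wherever $\sqrt2\,|t/R|^{1/4}<1$.

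The two skinning maps therefore agree on an open set, and hence everywhere. So $\varphi$ is an equivalence, and it induces $h$ on the boundary near the chosen point. There are finitely many equivalences, so by continuity one of them takes $\rho$ to $\rho'$. The converse was noted above. $\Box$

The graph of sites in section III is the main obstacle in small genus. It remains to decide whether Theorem B holds in genus two and three, and whether its analogue holds for the closure of Schottky space.

\end{document}
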